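# Dimension rigidity without conformality: self-affine sets and Anosov limit sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E\subset\mathbb R^d$ be a self-affine set that has irreducible linear parts and is not totally disconnected. We prove that either $\dim_H E>1$ or $E$ lies in a Lipschitz graph. No separation condition is assumed. The same method extends Bowen's rigidity theorem to all irreducible projective Anosov representations. Unless the group is virtually free, the limit set has Hausdorff dimension one exactly when it is a Lipschitz circle, and exactly when the representation is positively ratioed. For Zariski dense Borel Anosov surface groups in $\mathrm{PSL}_d(\mathbb R)$, the flag limit curve has dimension one exactly when the representation is Hitchin.

## 1. Introduction

### Previous results

Bowen [Bo] proved that the limit set of a quasi-Fuchsian group is a round circle or has Hausdorff dimension greater than one. Mayer and Urbański [MU] proved the corresponding dichotomy for self-conformal sets, in every topological dimension. Käenmäki [Kä] extended it to maps that are conformal only on the limit set, under the open set condition. These proofs magnify small pieces with bounded distortion, which requires conformality.

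In the nonconformal setting, the strongest general results are dimension formulas.

* **Self-affine sets.** The Hausdorff and affinity dimensions agree under irreducibility and separation hypotheses. This is due to Bárány–Hochman–Rapaport and Hochman–Rapaport in the plane [BHR, HR], and to Rapaport in $\mathbb R^3$ (see [LPZ]). Li–Pan–Zhang [LPZ] proved it in every dimension, for Zariski dense linear parts under the strong open set condition. Without separation, their formula for measures involves an entropy that their method does not determine.
* **Anosov limit sets.** Li–Pan–Xu [LPX] proved the dimension formula for irreducible subgroups of $\mathrm{PGL}_3(\mathbb R)$. They asked whether, for surface groups, dimension one characterizes Hitchin representations. Yao [Y] proved that it does. In arbitrary dimension, Pozzetti–Sambarino–Wienhard [PSW2] computed a critical exponent under the *assumption* that the limit set is Lipschitz.

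We prove rigidity at Hausdorff dimension one in every ambient dimension, without using a dimension formula.

### New results

A *Lipschitz graph* is an arc $C\subset\mathbb R^d$ for which some linear functional $\lambda$ satisfies $|\lambda(x-y)|\ge|x-y|$ for all $x,y\in C$. A *Lipschitz circle* in a manifold is a topological circle that is locally a Lipschitz graph in smooth charts.

**Theorem A.** *Let $E$ be the attractor of finitely many invertible affine contractions $\varphi_i(x)=A_ix+t_i$ of $\mathbb R^d$. Suppose that $E$ is not totally disconnected and that $\dim_HE=1$.*

1. *If the family $(A_i)$ is irreducible, or more generally completely reducible, then $E$ is contained in a Lipschitz graph.*
2. *If $E$ is connected, then, whatever the $A_i$ are, some linear functional is injective on $E$. Thus $E$ is the graph of a continuous map on an interval.*

Complete reducibility means that every invariant subspace has an invariant complement. Arbitrary overlaps are allowed.

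"Lipschitz" cannot be improved to $C^1$. The maps $(x/2,\,y/3)$ and $((x+1)/2,\,(2y+1)/3)$ generate the graph of a singular increasing function, which is not a $C^1$ curve. The hypothesis in (1) cannot be dropped either, since the Takagi graph is self-affine, has dimension one and has infinite length.

Now let $\Gamma$ be a word hyperbolic group and $V=\mathbb R^d$. Write $\sigma_1\ge\sigma_2\ge\cdots$ for singular values. A representation $\rho:\Gamma\to\mathrm{PGL}(V)$ is *projective Anosov* if $\frac{\sigma_2}{\sigma_1}(\rho(\gamma))$ decays exponentially in the word length $|\gamma|$. It then has limit maps $\xi:\partial\Gamma\to\mathbb P(V)$ and $\xi^*:\partial\Gamma\to\mathbb P(V^*)$. Put $\Lambda=\xi(\partial\Gamma)$, and let $\delta(\rho)$ be the critical exponent of the series $\sum_\gamma\frac{\sigma_2}{\sigma_1}(\rho(\gamma))^s$.

If $\partial\Gamma$ is a circle, we call $\rho$ *positively ratioed* when, for all $x\ne y$, the function
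$$z\longmapsto\left|\frac{\xi^*(x)(\xi(z))}{\xi^*(y)(\xi(z))}\right| \tag{1}$$
is strictly monotone on both components of $\partial\Gamma\setminus\{x,y\}$. This is positivity of the unsymmetrized cross ratio; the terminology comes from [MZ].

**Theorem B.** *Let $\rho$ be an irreducible projective Anosov representation of a group $\Gamma$ that is not virtually free. The following are equivalent.*

* (a) $\dim_H\Lambda=1$.
* (b) *$\Lambda$ is a Lipschitz circle.*
* (c) $\delta(\rho)=1$.
* (d) *$\partial\Gamma$ is a circle and $\rho$ is positively ratioed.*

*If they fail, then $\dim_H\Lambda>1$. The implication* (a)⇒(d) *also holds without irreducibility.*

The implication (b)⇒(c) is [PSW2, Theorem A]. The implication (c)⇒(a) follows from the bound $\dim_H\Lambda\le\delta(\rho)$ of [GMT, PSW1]. The new content is that (a), or (c), forces (b) and (d). Through the standard projective embeddings of flag manifolds, the theorem applies to Zariski dense Anosov subgroups of every semisimple group.

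**Theorem C.** *Let $S$ be a closed oriented surface of genus at least two, let $d\ge3$, and let $\rho:\pi_1S\to\mathrm{PSL}_d(\mathbb R)$ be Zariski dense and Borel Anosov. Its limit curve in the full flag manifold has Hausdorff dimension one if and only if $\rho$ is Hitchin.*

Section 7 discusses topological dimension greater than one, where we obtain only a partial result.

### Method

We magnify scalar functions on the set instead of the set itself. After normalization, their pullbacks form a compact family, however nonconformal the maps are. If every function in this family folds back on itself somewhere, then typical level sets branch at a positive proportion of scales, and the dimension exceeds one. Otherwise we obtain a monotone function, which we spread around by the dynamics. The idea of proving dimension greater than one through level sets goes back to Przytycki and Urbański's work on Weierstrass-type graphs [PU].

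We write $\lesssim$ and $\asymp$ for inequalities up to constants. Balls $B(x,r)$ and neighbourhoods $N_s(K)$ are closed.

## 2. Folds force dimension

A *fold* of a continuous real function is a pair of disjoint continua whose images share a nondegenerate interval. We use three elementary facts.

* **(F1)** A fold persists, with at least half of its overlap, under sufficiently small uniform perturbations of the function. This holds because images of continua are intervals.
* **(F2)** A fold-free function is monotone on every arc and constant on every topological circle. Indeed, if $s<t<u$ lie on an arc and $f(t)>\max\{f(s),f(u)\}$, then $[s,t-\epsilon]$ and $[t+\epsilon,u]$ form a fold for small $\epsilon$. Minima are treated in the same way.
* **(F3)** An arc along which all coordinates are monotone is a Lipschitz graph. Take $\lambda$ to be a signed sum of the coordinates.

**Lemma 1.** *Let $X$ be a compact metric space, $\pi:B(x_0,3r_0)\to\mathbb R^d$ a continuous map, and $\ell$ a linear functional. Put $f=\ell\circ\pi$ and $\omega(x,r)=\operatorname{diam}f(B(x,r))$. Suppose there are $c\in(0,1)$ and $\beta\ge2$ such that the following hold for all $x\in B(x_0,r_0)$ and $0<r\le r_0$.*

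* (i) $\omega(x,r)\ge c\,\omega(x,2r)>0$.
* (ii) *There are compact sets $K_0,K_1\subset B(x,r)$ such that $f(K_0)\cap f(K_1)$ contains an interval of length $c\,\omega(x,r)$, and*
$$\operatorname{dist}\big(\pi N_{cr}(K_0),\pi N_{cr}(K_1)\big)\ge c\,\omega(x,r)^\beta .$$

*Then the image of $\pi$ has Hausdorff dimension greater than one.*

*Proof.* A *piece* is a pair $P=(K,s)$, where $K$ is compact, $0<s\le cr_0/2$, $\operatorname{diam}K\le2s/c$, and $\widehat P:=N_s(K)\subset B(x_0,r_0)$. It *lies over* a nondegenerate interval $J$ if $J\subset f(K)$.

Applying (ii) to $B(x_0,r_0/2)$ gives a piece lying over some interval. After an affine change of $f$, which only changes constants, we may take this interval to be $[0,1]$. Let $L$ be the Lipschitz constant of $f$ as a function of $\pi$.

*Splitting.* We claim that there is $\theta\in(0,1)$ with the following property. If $P$ lies over $J$, then there are an interval $J'\subset J$ with $|J'|\ge\theta|J|$ and pieces $P_0,P_1$ over $J'$ such that
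$$\widehat P_0,\widehat P_1\subset\widehat P,\qquad \operatorname{dist}(\pi\widehat P_0,\pi\widehat P_1)\ge\theta|J|^\beta. \tag{2}$$

Choose $x\in K$ such that $f(x)$ is the midpoint of $J$. Let $r$ be the largest of $s/2,s/4,\dots$ with $\omega(x,r)\le|J|/2$. Then $\omega(x,4r/c)\ge|J|/2$. This follows from maximality if $r<s/2$, and from $K\subset B(x,4r/c)$ if $r=s/2$.

Since $4r/c\le r_0$, a bounded number of applications of (i) gives $\omega(x,r)\gtrsim|J|$. Apply (ii) and put $P_j=(K_j,cr)$. The claim follows, because $\widehat P_j\subset B(x,2r)\subset\widehat P$ and $f(B(x,r))\subset J$.

*A random branch.* Fix an integer $q\ge2/\theta$. We build a tree whose nodes of level $n$ are pairs $(P,J)$, where $J$ is a closed $q$-adic interval of length $q^{-n}$ and $P$ lies over $J$. The root is the piece over $[0,1]$.

Given a node $(P,J)$, the interval $J'$ contains one of the $q$ equal subintervals of $J$. Call it $J^*$. The children of the node are:

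* $(P,J'')$ for each of the other $q-1$ subintervals $J''$, each with probability $1/q$;
* $(P_0,J^*)$ and $(P_1,J^*)$, each with probability $1/(2q)$.

Call a step of the second kind a *split*. Follow a random branch, and let $S_n$ count the splits among its first $n$ steps. Almost surely $S_n/n\to1/q$.

The intervals of the branch shrink to a uniformly distributed point $t\in[0,1]$. Each split at least halves $s$, so the sets $\widehat P$ almost surely shrink to a point $z$, and $f(z)=t$. Let $\nu$ be the law of $\pi(z)$. A node of level $n$ has probability $q^{-n}2^{-S_n}$, and conditionally on that node, $t$ is uniform in its interval.

*Local dimension.* Fix a typical branch. By Borel–Cantelli, $\operatorname{dist}(t,q^{-n}\mathbb Z)\ge n^{-2}q^{-n}$ for large $n$. Put $\epsilon_n=\frac12\theta q^{-\beta n}$.

Consider another branch, with limits $t'$ and $z'$, such that $|\pi z-\pi z'|\le\epsilon_n$. Then $|t-t'|\le L\epsilon_n$. For large $n$, the two branches therefore have the same intervals up to level $n$. By (2), they also make the same choices at all splits up to level $n$. Hence
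$$\nu\big(B(\pi z,\epsilon_n)\big)\le 2L\epsilon_n\,2^{-S_n}.$$
So the lower local dimension of $\nu$ is almost everywhere at least $1+\dfrac{\log2}{\beta q\log q}$. The mass distribution principle finishes the proof. ∎

## 3. Proof of Theorem A

Restricting to the affine hull, we may assume that $E$ affinely spans $\mathbb R^d$. This preserves complete reducibility. For a finite word $w$, let $\varphi_w$ be the corresponding composition, let $A_w$ be its linear part, and put $E_w=\varphi_w(E)$.

**Lemma 2.** *Every nonzero subspace $M\subset(\mathbb R^d)^*$ that is invariant under the maps $\ell\mapsto\ell\circ A_i$ contains a nonzero functional that is fold-free on $E$.*

*Proof.* Suppose not. By (F1) and compactness of the unit sphere of $M$, there is $\eta>0$ such that every unit functional in $M$ has a fold $(C_0,C_1)$ with overlap at least $\eta$ and $\operatorname{dist}(C_0,C_1)\ge\eta$.

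Let $X$ be the space of infinite words, with metric $2^{-n}$, where $n$ is the length of the common prefix. Let $\pi:X\to E$ be the coding map, take $r_0=1$, and fix a unit functional $\ell\in M$.

A ball $B(x,r)$ is a cylinder $[w]$ with $2^{-|w|}\asymp r$. Since $E$ spans,
$$\omega(x,r)=\operatorname{diam}\,(\ell\circ A_w)(E)\asymp\|\ell\circ A_w\|.$$
The $A_i$ are invertible, so (i) holds.

Take the fold $(C_0,C_1)$ of $\ell\circ A_w/\|\ell\circ A_w\|$, and put $K_j=\{wu:\pi(u)\in C_j\}$. The images of these sets under $\ell\circ\pi$ share an interval of length $\eta\|\ell\circ A_w\|$. For a small constant $c$ we have $\pi N_{cr}(K_j)\subset\varphi_w(N_{\eta/3}(C_j))$. The distance between these two sets is at least $\frac\eta3\sigma_d(A_w)$, which is $\gtrsim\|A_w\|^\beta$ for a large fixed $\beta$.

So (ii) holds, and Lemma 1 contradicts $\dim_HE=1$. ∎

**Proof of (2).** A connected attractor is arcwise connected [Ha]. Let $\ell\ne0$ be fold-free on $E$, and suppose that $\ell(x)=\ell(y)=t$ with $x\ne y$. By (F2), $\ell\equiv t$ on an arc from $x$ to $y$.

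Choose three disjoint sets $E_w$ meeting this arc. They are continua, and their images under $\ell$ are nondegenerate intervals containing $t$. Two of these intervals share a nondegenerate interval. This is a fold, a contradiction.

**Proof of (1).** If $\ell$ is fold-free, so is $\ell\circ A_i$, because $\varphi_i$ carries a fold of $\ell\circ A_i$ to a fold of $\ell$. The span of the fold-free functionals is therefore invariant. By Lemma 2, an invariant complement of this span must be zero. So there is a basis $\ell_1,\dots,\ell_d$ of fold-free functionals.

By (F2) and (F3), every arc in $E$ is a Lipschitz graph. Moreover, any pairwise disjoint continua $C_k\subset E$ satisfy
$$\sum_k\operatorname{diam}C_k\lesssim\sum_j\sum_k|\ell_j(C_k)|\le\sum_j\operatorname{diam}\ell_j(E).$$

Let $C\subset E$ be a nondegenerate continuum and let $r$ be small. Each ball of radius $r$ centred on $C$ contains a subcontinuum of $C$ of diameter at least $r$. Hence a $3r$-separated subset of $C$ has $O(1/r)$ points, and $\mathcal H^1(C)<\infty$. It follows that $C$ is arcwise connected [Fa, Chapter 3].

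Let $D\ne0$ be the span of all differences $x-y$ with $x,y$ in the same component of $E$. This subspace is invariant, so it has an invariant complement $D'$. By Lemma 2, there is a fold-free $\ell\ne0$ vanishing on $D'$. Each $\ell\circ A_w$ is nonzero and vanishes on $D'$, so it does not vanish on $D$. Thus *every $E_w$ contains an arc on which $\ell$ is nonconstant*.

Fix one such arc $C$. Choose $x\in C$ with $\ell(x)$ in the interior of $\ell(C)$, and then $E_w\ni x$ so small that $\ell(E_w)\subset\ell(C)$. Every $E_{wu}$ contains an arc whose image is a nondegenerate subinterval of $\ell(C)$. Since $\ell$ is fold-free, that arc meets $C$.

So $C$ meets every $E_{wu}$. As $C$ is closed, $E_w\subset C$. Hence $E$ lies in the Lipschitz graph $\varphi_w^{-1}(C)$. ∎

## 4. Anosov representations: finding a fold-free function

Let $\rho$ be irreducible and projective Anosov, with $\Gamma$ not virtually free. We write $\gamma$ also for a matrix representing $\rho(\gamma)$. For $a,b\in V^*$, we regard $a/b$ as a function on $\mathbb P(V)$, or on $\partial\Gamma$ via $\xi$, wherever $b\ne0$.

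### Standard facts

We use the following facts; see [GW, GGKW, BPS].

**(S1)** The limit maps are continuous, injective and equivariant, and $\xi^*(x)(\xi(y))=0$ exactly when $x=y$. If $\gamma_n\to x$ and $\gamma_n^{-1}\to p$, then suitable scalar multiples of $\gamma_n$ converge to a rank one operator with image $\xi(x)$ and kernel $\ker\xi^*(p)$. The dual representation $\rho^*$ is projective Anosov, with $\xi$ and $\xi^*$ interchanged.

Any finite subset of $\partial\Gamma$ can be moved into any nonempty open set $U$. Hence *$\xi(U)$ spans $V$*. By (S1), finite index subgroups still act irreducibly. Passing to such a subgroup does not affect (a)–(d), so we may also assume the following.

**(S2)** The group $\rho(\Gamma)$ is Zariski dense in a connected semisimple group $G<\mathrm{PGL}(V)$. The set $\Lambda$ lies in the orbit $\mathcal F=G/P_\Theta$ of the highest weight line, where $\Theta$ is a nonempty set of simple restricted roots. For $x\ne y$, the $G$-orbit of $(\xi(x),\xi(y))$ is open in $\mathcal F\times\mathcal F$.

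Call $\rho$ *fundamental* if $\Theta$ is a single root. The stabilizer algebra of a point of $\mathcal F$ is then a maximal proper subalgebra of $\mathfrak g$. The dual of a fundamental representation is fundamental.

**(S3)** For each $\alpha\in\Theta$, composing $\rho$ with the Tits representation of $G$ associated with $\alpha$ gives a fundamental irreducible projective Anosov representation $\rho_\alpha$. Its limit map $\xi_\alpha$ is $\xi$ followed by the smooth projection $G/P_\Theta\to G/P_\alpha$. The highest restricted weights satisfy $\chi=\sum_{\alpha\in\Theta}n_\alpha\chi_\alpha$ with $n_\alpha>0$. Consequently, for unit representatives in suitable Euclidean norms,
$$|\xi^*(x)(\xi(z))|=\prod_{\alpha\in\Theta}|\xi_\alpha^*(x)(\xi_\alpha(z))|^{n_\alpha}. \tag{3}$$
Indeed, on the open Bruhat cell, the highest matrix coefficient of $n^-man$ has modulus $e^{\chi(\log a)}$.

### Rescaling

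Fix a visual metric $d_\infty\asymp e^{-\varepsilon(\cdot|\cdot)}$ on $\partial\Gamma$, of diameter at most one. For $x\in\partial\Gamma$ and $0<r\le1$, let $\gamma=\gamma(x,r)$ be the element at distance $\lfloor\varepsilon^{-1}\log(1/r)\rfloor$ along a geodesic ray from the identity to $x$.

Then $e^{-\varepsilon(\gamma|y)}\asymp\max\{r,d_\infty(x,y)\}$. Changing the base point in Gromov products gives
$$d_\infty(\gamma^{-1}y,\gamma^{-1}z)\asymp\frac{r\,d_\infty(y,z)}{\max\{r,d_\infty(x,y)\}\,\max\{r,d_\infty(x,z)\}}, \tag{4}$$
$$e^{-\varepsilon(\gamma^{-1}|\gamma^{-1}y)}\asymp\frac r{\max\{r,d_\infty(x,y)\}}. \tag{5}$$

We record two consequences. First,
$$\|\gamma v\|\asymp\|\gamma\|\,\|v\|\qquad\text{for }y\in B(x,2r),\ v\in\xi(\gamma^{-1}y). \tag{6}$$
Otherwise (S1) would give sequences $\gamma_n^{-1}$ and $\gamma_n^{-1}y_n$ with the same limit, whereas their Gromov products are bounded by (5).

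Second, for some $\kappa>0$,
$$\operatorname{dist}(\xi(y),\xi(z))\gtrsim d_\infty(y,z)^\kappa. \tag{7}$$
To see this, take $\gamma=\gamma(y,d_\infty(y,z))$. By (4), $\gamma^{-1}$ moves the two points a definite distance apart. Its Lipschitz constant on $\mathbb P(V)$ is $e^{O(|\gamma|)}$.

**Proposition 3.** *Suppose $\dim_H\Lambda\le1$. Let $\mathcal W$ be a nonempty closed $\Gamma$-invariant set of two-dimensional subspaces of $V^*$. Then there are $p\in\partial\Gamma$ and a basis $a,b$ of some $W\in\mathcal W$ such that $b\in\xi^*(p)$ and $a/b$ is fold-free on $\partial\Gamma\setminus\{p\}$.*

*Proof.* Choose $W_0\in\mathcal W$, a basis $a_0,b_0$ of $W_0$, and a ball $B(x_0,3r_0)$ with $r_0\le1$ on which $b_0\ne0$. On this ball, let $\pi(y)$ be the vector of $\xi(y)$ at which $b_0=1$, and put $f=a_0\circ\pi$. The image of $\pi$ is bi-Lipschitz equivalent to a subset of $\Lambda$.

*Normalized pullbacks.* Let $x\in B(x_0,r_0)$, $r\le r_0$ and $\gamma=\gamma(x,r)$. Choose an orthonormal basis $a_\gamma,b_\gamma$ of $W_0\circ\gamma$ with $b_\gamma$ proportional to $b_0\circ\gamma$. Then, for some real numbers $s_\gamma\ne0$ and $t_\gamma$,
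$$f\circ\gamma=s_\gamma F_\gamma+t_\gamma,\qquad F_\gamma=a_\gamma/b_\gamma .$$

By (6), $\|b_0\circ\gamma\|\asymp\|\gamma\|$, and $|b_\gamma|\asymp1$ on unit vectors representing points of $\xi(\gamma^{-1}B(x,2r))$. So $F_\gamma$ is uniformly bounded on $\gamma^{-1}B(x,2r)$.

By (4), $\gamma^{-1}B(x,r)$ contains $B(\gamma^{-1}x,2\eta)$ for a fixed $\eta>0$. The oscillation of $F_\gamma$ on this ball is bounded below. Indeed, every functional $a_\gamma-\tau b_\gamma$ has norm at least one, and the ball contains one of finitely many fixed open sets, each of which has image spanning $V$. Therefore
$$\omega(x,r)\asymp\omega(x,2r)\asymp|s_\gamma|=\frac{\|(a_0\circ\gamma)\wedge(b_0\circ\gamma)\|}{\|b_0\circ\gamma\|^2}\lesssim\frac{\sigma_2}{\sigma_1}(\gamma)\lesssim r^{\kappa'} \tag{8}$$
for some $\kappa'>0$. In particular, hypothesis (i) of Lemma 1 holds.

*A locally fold-free limit.* Let $\mathcal K$ be the closure of the set of triples $(\gamma^{-1}x,a_\gamma,b_\gamma)$. It is compact. For $(x',a',b')\in\mathcal K$, the span of $a',b'$ belongs to $\mathcal W$, and $b'\ne0$ on $B(x',\eta)$.

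Suppose that every such $a'/b'$ has a fold in $B(x',\eta)$. By (F1) and compactness, every $F_\gamma$ then has a fold $(C_0,C_1)$ in $B(\gamma^{-1}x,2\eta)$ whose overlap and separation are bounded below.

Put $K_j=\gamma C_j\subset B(x,r)$. By (8), the images $f(K_j)$ share an interval of length $\gtrsim\omega(x,r)$. By (4), $d_\infty(K_0,K_1)\gtrsim r$. For small $c$ and large $\beta$, (7) and (8) now give
$$\operatorname{dist}\big(\pi N_{cr}(K_0),\pi N_{cr}(K_1)\big)\gtrsim r^\kappa\gtrsim\omega(x,r)^\beta .$$
Lemma 1 gives $\dim_H\Lambda>1$, a contradiction. So some $a'/b'$ is defined and fold-free on a nonempty open set $U$.

*Globalization.* Choose $h\in\Gamma$ of infinite order with attracting point $h^+\in U$, and let $p=h^-$ be its repelling point. Take orthonormal bases $a_n,b_n$ of $\operatorname{span}(a',b')\circ h^n$, with $b_n$ proportional to $b'\circ h^n$.

Along a subsequence these converge to a basis $a,b$ of some $W\in\mathcal W$, and $b\in\xi^*(p)$ by (S1). A fold of $a/b$ in $\partial\Gamma\setminus\{p\}$ would be a fold of $a_n/b_n$ for large $n$ in the subsequence. Its image under $h^n$ would eventually be a fold of $a'/b'$ in $U$, which is impossible. ∎

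## 5. Proof of Theorem B

We first need an algebraic lemma.

**Lemma 4.** *Let $\rho$ be fundamental. Let $a,b\in V^*$ be independent, let $[v]\in\mathcal F$, and let $X\in\mathfrak g$ satisfy $Xv\notin\mathbb Rv$. Then $(a\wedge b)(gv\wedge gXv)$ does not vanish for all $g\in G$.*

*Proof.* Define $\psi(g)=a(gv)/b(gv)$ on the nonempty open set where $b(gv)\ne0$. Its derivative along a left-invariant vector field $Y$ is
$$Y\psi(g)=-\frac{(a\wedge b)(gv\wedge gYv)}{b(gv)^2}.$$
The fields $Y$ with $Y\psi\equiv0$ form a subalgebra containing the stabilizer algebra of $[v]$. If this subalgebra contained $X$, it would equal $\mathfrak g$ by maximality, and $\psi$ would be locally constant. By analyticity, some $a-\tau b$ would then vanish on $G[v]$, contradicting irreducibility. ∎

Since $\Gamma$ is not virtually free, $\partial\Gamma$ contains a topological circle $C$, by a theorem of Bonk and Kleiner [BK]. In particular $\dim_H\Lambda\ge1$. In Steps 1–4 we assume (a).

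### Step 1. The boundary is a circle

Apply Proposition 3 with $\mathcal W$ the whole Grassmannian, obtaining $p,a,b$. Suppose that $C\ne\partial\Gamma$. Fix distinct points $x,y\in C$ and nonzero vectors $v\in\xi(x)$, $w\in\xi(y)$.

Given $\gamma\in\Gamma$, choose $h\in\Gamma$ of infinite order with $h^-\notin\gamma C$ and $h^+\ne p$. For large $n$ the circle $h^n\gamma C$ avoids $p$, so $a/b$ is constant on it by (F2). Thus $a\wedge b$ annihilates $h^n\gamma(v\wedge w)$ for all large $n$. The span of these bivectors is invariant under the invertible map $h$, so it contains $\gamma(v\wedge w)$.

By Zariski density, $(a\wedge b)(gv\wedge gw)=0$ for every $g\in G$. By (S2), the form $a\wedge b$ therefore vanishes on a product of two nonempty open subsets of $\mathcal F$. Each of these subsets spans $V$, by analyticity and irreducibility. So $a\wedge b=0$, a contradiction.

Hence $\partial\Gamma=C$. Passing to a subgroup of index at most two, we assume that $\Gamma$ preserves its orientation.

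### Step 2. If $\rho$ is fundamental, then $\Lambda$ is a Lipschitz circle

Fix $z\in\partial\Gamma$ and a nonzero $v\in\xi(z)$. A nonzero tangent vector to $\mathcal F$ at $[v]$ is represented by some $Xv\notin\mathbb Rv$.

By Lemma 4 and analyticity, the product $b(gv)\cdot(a\wedge b)(gv\wedge gXv)$ is not identically zero on $G$. By Zariski density, it is nonzero at some $\gamma\in\Gamma$. This means that $\gamma z\ne p$, and that the differential of $(a/b)\circ\gamma$ does not annihilate the given tangent vector.

Consequently, finitely many functions $(a/b)\circ\gamma$ with $\gamma z\ne p$ form a smooth chart of $\mathcal F$ near $\xi(z)$. By (F2), each is monotone on an arc around $z$. Now apply (F3).

### Step 3. If $\rho$ is fundamental, then it is positively ratioed

By Step 2 and [PSW2, Theorem A], $\delta(\rho)=1$. Replacing $\gamma$ by $\gamma^{-1}$ in the series shows that $\delta(\rho^*)=\delta(\rho)$. So $\Lambda^*=\xi^*(\partial\Gamma)$ also has dimension one, and Step 2 shows that it is a Lipschitz circle.

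Let $m$ and $m^*$ be the length measures of $\Lambda$ and $\Lambda^*$, viewed on $\partial\Gamma$. Both are quasi-invariant under $\Gamma$. Choose local unit lifts $v=v(z)$ of $\xi$ and $\phi=\phi(x)$ of $\xi^*$. Their arclength derivatives $v'$ and $\phi'$ exist almost everywhere, with $v\wedge v'\ne0$ and $\phi\wedge\phi'\ne0$. For $x\ne z$, put
$$k(x,z)=\partial_x\partial_z\log|\phi(v)|=\frac{(\phi\wedge\phi')(v\wedge v')}{\phi(v)^2}.$$

This function is bounded outside any neighbourhood of the diagonal. For disjoint arcs $[x_1,x_2]$ and $[z_1,z_2]$,
$$\int_{x_1}^{x_2}\!\!\int_{z_1}^{z_2}k\,dm\,dm^*=\log\left|\frac{\phi(x_2)(v(z_2))\;\phi(x_1)(v(z_1))}{\phi(x_1)(v(z_2))\;\phi(x_2)(v(z_1))}\right|. \tag{9}$$
Hence $k\,dm\,dm^*$ is $\Gamma$-invariant. We show that it has constant sign by a version of the Hopf argument.

For Borel sets $A,J$ with disjoint closures, define
$$D(A,J)=\int_A\min\Big\{\int_Jk^+(x,\cdot)\,dm,\ \int_Jk^-(x,\cdot)\,dm\Big\}\,dm^*(x),$$
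where $k^\pm$ are the positive and negative parts of $k$. This quantity is $\Gamma$-invariant and additive in $A$. We claim that $D(I,J)=0$ for disjoint closed arcs $I,J$.

For small $r$, take a maximal $r$-separated set $\{x_i\}\subset I$, and put
$$\gamma_i=\gamma(x_i,r),\qquad A_i=\gamma_i^{-1}(I\cap B(x_i,r)),\qquad J_i=\gamma_i^{-1}J.$$
Constants may now depend on $I$ and $J$, but not on $r$. By (4), $\operatorname{diam}J_i\lesssim r$, and $d_\infty(A_i,J_i)\ge\eta$ for some $\eta>0$.

The sets $J_i$ have bounded overlap. Indeed, if $z\in J_i$, then (5) gives $(\gamma_i^{-1}|z)\ge|\gamma_i|-O(1)$. So $\gamma_i^{-1}$ lies within bounded distance of $\gamma(z,r)$. Also, a given element $\gamma$ equals $\gamma_i$ for boundedly many $i$, since the corresponding points $\gamma^{-1}x_i$ are uniformly separated by (4).

Put $g_x=k(x,\cdot)\mathbf 1_{\{d_\infty(x,\cdot)\ge\eta\}}$. Then
$$D(I,J)\le\sum_iD(A_i,J_i)\le\int\sum_i\min\Big\{\int_{J_i}g_x^+\,dm,\ \int_{J_i}g_x^-\,dm\Big\}\,dm^*(x).$$
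If $g_x$ is replaced by a continuous function, the inner sum tends to zero as $r\to0$. By bounded overlap, the same holds for every function in $L^1(m)$. Dominated convergence proves the claim.

Apply the claim to all pairs of arcs with endpoints in a countable dense set. For almost every $x$, the function $k(x,\cdot)$ is then almost everywhere nonnegative or almost everywhere nonpositive. It is not almost everywhere zero, since it is the derivative of the nonconstant function $z\mapsto\phi'(v(z))/\phi(v(z))$. Let $s(x)=\pm1$ be its sign.

The same argument for $\rho^*$ gives a sign $t(z)$ for $k(\cdot,z)$. Both $s$ and $t$ are $\Gamma$-invariant almost everywhere.

On the set $Z=\{(x,z):s(x)\ne t(z)\}$ we have $k=0$ almost everywhere. Up to null sets, $Z$ is invariant under each map $(x,z)\mapsto(x,\gamma z)$. If $Z$ had positive measure, there would be a pair $(x,z)$ at which the derivatives exist and $k(x,\gamma z)=0$ for every $\gamma$. That is,
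$$(\phi\wedge\phi')(\gamma v\wedge\gamma v')=0\qquad\text{for all }\gamma\in\Gamma .$$
Since $v'$ represents a nonzero tangent vector to $\mathcal F$, this contradicts Lemma 4 and Zariski density.

So $s(x)=t(z)$ for almost every pair, and $k$ has constant sign. By (9), the functions (1) are monotone on both arcs. They are strictly monotone because the image of every open arc spans $V$.

### Step 4. (a) implies (d)

By (S3), the limit set of each $\rho_\alpha$ is a Lipschitz image of $\Lambda$, so it has dimension one. By Step 3, the function (1) for $\rho_\alpha$ increases strictly from $0$ to $\infty$ along each arc from $x$ to $y$. By (3), so does the function (1) for $\rho$.

### Step 5. The remaining assertions

Assume (d) and fix $z$. Choose $x_1,\dots,x_d\ne z$ such that the $\xi^*(x_i)$ form a basis of $V^*$. The ratios $\xi^*(x_i)/\xi^*(x_d)$, for $i<d$, are affine coordinates near $\xi(z)$, and each is monotone along $\Lambda$ there. So (F3) gives (b). The known implications (b)⇒(c)⇒(a) complete the equivalence.

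Finally, let $\rho$ be reducible and satisfy (a). Put $V_1=\operatorname{span}\Lambda$ and $V_0=V_1\cap\bigcap_x\ker\xi^*(x)$. By (S1), an invariant subspace of $V_1$ that is not contained in $V_0$ contains $\Lambda$. So $V_1/V_0$ is irreducible.

The rank one limits in (S1) are nonzero on $V_1/V_0$. Hence the operator norms on this quotient are comparable to the original ones, and the quotient is projective Anosov. It has the same functions (1), and its limit set is a Lipschitz image of $\Lambda$. The irreducible case gives (d). ∎

## 6. Proof of Theorem C

Put $\Gamma=\pi_1S$, and let $\Xi=(\Xi^1,\dots,\Xi^{d-1})$ be the flag limit map. If $\rho$ is Hitchin, each $\Xi^k$ has $C^1$ image [La, PSW1]. The flag curve is then rectifiable, so it has dimension one.

Conversely, suppose that the flag curve has dimension one. Each $\wedge^k\rho$ is irreducible and projective Anosov, and its limit set $\Xi^k(\partial\Gamma)$ has dimension one.

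For $p\in\partial\Gamma$, choose a basis with $\Xi^j(p)=\langle e_1,\dots,e_j\rangle$ for all $j$. Let $F^-$ be the opposite coordinate flag. For $z\ne p$, write $\Xi(z)=u(z)F^-$ with $u(z)$ upper unitriangular.

*The superdiagonal entries of $u$ are strictly monotone.* Fix $j$. The entry $u_{j,j+1}(z)$ is the value of $a/b$ on $\Xi^{d-j}(z)$, where
$$a=e_j^*\wedge e_{j+2}^*\wedge\dots\wedge e_d^*,\qquad b=e_{j+1}^*\wedge e_{j+2}^*\wedge\dots\wedge e_d^*.$$
The nonzero elements of $W(p)=\operatorname{span}(a,b)$ are the decomposable forms whose kernels lie between $\Xi^{j-1}(p)$ and $\Xi^{j+1}(p)$. So $\{W(p):p\in\partial\Gamma\}$ is closed and invariant.

Apply Proposition 3 to this family and to $\wedge^{d-j}\rho$. It gives a plane $W(q)$ and a point $p$ with
$$\Xi^{j-1}(q)\subset\Xi^j(p)\subset\Xi^{j+1}(q).$$
If $p\ne q$, transversality forces $j=1$ and $j+1=d$, which is excluded. So $p=q$, and $u_{j,j+1}$ is fold-free for this $p$.

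The orbit of $p$ is dense, so by (F1) the same holds for every $p$. Thus $u_{j,j+1}$ is monotone on $\partial\Gamma\setminus\{p\}$. It is strictly monotone because the images of open arcs span $\wedge^{d-j}\mathbb R^d$.

Fix $p$ and order the line $\partial\Gamma\setminus\{p\}$. After changing the signs of the $e_i$, all the $u_{j,j+1}$ are increasing. For $y<z$ put $w(y,z)=u(y)^{-1}u(z)$. Its superdiagonal entries are
$$\Delta_j=u_{j,j+1}(z)-u_{j,j+1}(y)>0.$$

*The higher entries are of higher order.* For $i<j$, the ratio $w_{ij}/(\Delta_i\cdots\Delta_{j-1})$ is unchanged by diagonal conjugation. It therefore depends only on the $\mathrm{PGL}_d$-orbit of the triple $(\Xi(p),\Xi(y),\Xi(z))$, and it does so continuously. Since $\Gamma$ acts cocompactly on distinct triples, these ratios are bounded. Writing $\Delta=\sum_j\Delta_j$ and $E_{j,j+1}$ for matrix units, we obtain
$$w(y,z)=\prod_j(I+\Delta_jE_{j,j+1})+O(\Delta^2)\qquad\text{when }\Delta\le1 .$$

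*Positivity.* Given any $y<z$, divide $[y,z]$ into $n$ arcs with equal values of $\Delta$, and multiply these estimates. The matrix $w(y,z)$ is within $O(1/n)$ of a product of totally nonnegative matrices. Letting $n\to\infty$ shows that it is totally nonnegative.

Transversality of $\Xi(y)$ and $\Xi(z)$ says that all upper right corner minors of $w(y,z)$ are nonzero. A totally nonnegative unitriangular matrix with this property is totally positive [Lu].

Hence $(\Xi(p),\Xi(y_1),\dots,\Xi(y_n))$ is a positive tuple of flags whenever $y_1<\dots<y_n$. A representation with a continuous equivariant positive flag curve is Hitchin, by Fock and Goncharov [FG, Theorem 1.15]. ∎

## 7. Higher topological dimension

Lemma 1 is one-dimensional in an essential way. For projections to $\mathbb R^l$ with $l\ge2$, intervals are replaced by ellipsoids of unbounded eccentricity, and the splitting step fails. We do not prove an analogue of Theorem A with overlaps, or of Theorem B, for $l\ge2$. Under the hypotheses of [LPZ], however, their formula gives the dichotomy for every $l$ by a short argument.

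**Proposition 5.** *Suppose that the $A_i$ generate a Zariski dense subgroup of $\mathrm{GL}_d(\mathbb R)$ and that the strong open set condition holds. Let $l$ be the topological dimension of $E$, with $0<l<d$. Then either $\dim_HE>l$, or $E$ is $l$-rectifiable with $0<\mathcal H^l(E)<\infty$.*

*Proof.* If $\dim_HE=l$, the affinity dimension equals $l$ by [LPZ, Theorem 1.1]. The family $(\wedge^lA_i)$ is irreducible. So by [FK] there is an ergodic shift-invariant measure $\mu$ with $\mu[w]\asymp\|\wedge^lA_w\|$.

Covering $E_w$ by balls of radius $\sigma_l(A_w)$ gives $\mathcal H^l(\pi A)\lesssim\mu(A)$ for every Borel set $A$ of infinite words. In particular $\mathcal H^l(E)<\infty$.

A set of topological dimension $l$ has positive $l$-dimensional integralgeometric measure [Fe]. By the Besicovitch–Federer projection theorem, $E$ therefore contains a Borel $l$-rectifiable set $R$ with $\mathcal H^l(R)>0$.

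The set $A=\pi^{-1}\big(\bigcup_w\varphi_wR\big)$ has positive $\mu$-measure and contains its preimage under the shift. By ergodicity $\mu(A)=1$. Hence $\mathcal H^l\big(E\setminus\bigcup_w\varphi_wR\big)=0$. ∎
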